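# Stability is equivalent to generalized Gaussian bounds for convolution powers on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generalized Gaussian bounds for the convolution powers $\phi^{(n)}$ of $\phi:\mathbb Z^d\to\mathbb C$ are known when $|\widehat\phi|$ has finitely many maxima, each with a prescribed form of Taylor expansion. We remove these hypotheses. For exponentially decaying $\phi$, in every dimension, a generalized Gaussian bound holds if and only if $\sup_n\|\phi^{(n)}\|_1<\infty$. Both properties are equivalent to an explicit local condition on $\widehat\phi$, which allows non-isolated maxima. If the condition fails, then $\|\phi^{(n)}\|_1\ge c\log n$, and this rate is optimal. The same condition characterizes stability when $\widehat\phi$ is only $C^\infty$. This extends Thomée's 1965 characterization of maximum-norm stability to all dimensions.

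## 1. Introduction

Let $\phi:\mathbb Z^d\to\mathbb C$, let $\phi^{(n)}$ be its $n$-th convolution power, and put
$$F(\xi)=\sum_x\phi(x)e^{ix\cdot\xi},\qquad \xi\in\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d .$$
We always assume that $F$ is $C^\infty$ and that $\max|F|=1$. The function $F$ is analytic exactly when $\phi$ decays exponentially. This covers all explicit and all invertible implicit scalar one-step difference schemes with constant coefficients.

We call $\phi$ *stable* if $\sup_n\|\phi^{(n)}\|_1<\infty$. This is stability in the maximum norm of the scheme $u\mapsto\phi*u$.

Let $\Omega=\{|F|=1\}$. For $\omega\in\Omega$ and small $\xi$, write
$$F(\omega+\xi)=F(\omega)\exp\big(i\alpha_\omega\cdot\xi-P_\omega(\xi)\big),\qquad P_\omega(\xi)=O(|\xi|^2).$$
Since $|F|$ is maximal at $\omega$, the *drift* $\alpha_\omega$ is real and $\operatorname{Re}P_\omega\ge0$.

### 1.1 Previous results

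For $d=1$ and $\phi$ finitely supported on at least two points, Thomée [15] proved that $\phi$ is stable if and only if each $P_\omega$ begins with a term $\beta\xi^m$, with $m$ even and $\operatorname{Re}\beta>0$. See Hedstrom [10] for infinite supports.

Diaconis and Saloff-Coste [8] proved a generalized Gaussian bound under Thomée's condition, for finite support and a single maximum. Coulombel and Faye [6] allowed rational symbols and several maxima, under further assumptions on the drifts and tangency points. They removed those assumptions in [7], which treats analytic symbols and, following Coeuret [4], also gives asymptotic expansions.

For $d\ge2$, sufficient conditions for stability were found by Fedoryuk [9], Schreiber [14], Heiberg [12], and Randles and Saloff-Coste [13]. In [13], $\omega$ is said to be of *positive homogeneous type* if $P_\omega=Q+o(\operatorname{Re}Q)$, where the polynomial $Q$ is weighted homogeneous in suitable linear coordinates and $\operatorname{Re}Q$ is positive definite. That paper asks under what conditions $\phi$ is stable (Question (iv)).

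The best pointwise bound to date is due to Alves, Randles and Valdovinos [1]. They prove (2)–(3) below for analytic $F$, *assuming* that every point of $\Omega$ is of positive homogeneous type. This forces $\Omega$ to be finite. As they note, the one-dimensional division into parabolic and dispersive points is not exhaustive when $d\ge2$. To my knowledge, no necessary and sufficient condition for stability or for Gaussian bounds was known for $d\geq 2$, even for finite support.

### 1.2 Results

A *type* is a pair $(A,m)$, where $A\in GL_d(\mathbb R)$ and $m=(m_1,\dots,m_r)$ is a list of positive even integers with $0\le r\le d$. Put
$$N(\zeta)=\sum_{j\le r}|\zeta_j|^{m_j}\quad(\zeta\in\mathbb C^d),\qquad \mu=\sum_{j\le r}\frac1{m_j}.$$

**Definition.** A point $\omega\in\Omega$ is *parabolic* of type $(A,m)$ if there are $c,C>0$ such that, for all small $\xi\in\mathbb R^d$,
$$cN(\xi)\le\operatorname{Re}P_\omega(A\xi)\le|P_\omega(A\xi)|\le CN(\xi).\tag{1}$$

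For $r=d$ this is positive homogeneous type (see Lemma 5). For $r<d$ the maximum is not isolated.

Given a type and $\alpha\in\mathbb R^d$, set $y=A^{\mathsf T}(x-n\alpha)$ and
$$D(n,x)=\sum_{j\le r}\Big(\frac{|y_j|}{n^{1/m_j}}\Big)^{\frac{m_j}{m_j-1}}+\sum_{j>r}|y_j| .$$
When several triples $(\alpha_k,A_k,m^k)$ occur, we write $N_k,\mu_k,D_k$.

**Theorem 1.** *Let $\phi:\mathbb Z^d\to\mathbb C$ decay exponentially, with $\max|F|=1$. The following are equivalent.*

* **(a)** *$\phi$ is stable.*
* **(b)** *$\liminf_{n\to\infty}\|\phi^{(n)}\|_1/\log n=0$.*
* **(c)** *Every point of $\Omega$ is parabolic.*
* **(d)** *There are triples $(\alpha_k,A_k,m^k)$, $1\le k\le K$, and $C,c,L>0$ such that for all $n\ge1$,*
$$|\phi^{(n)}(x)|\le C\sum_{k=1}^K n^{-\mu_k}e^{-cD_k(n,x)}\qquad(|x|\le Ln),\tag{2}$$
$$|\phi^{(n)}(x)|\le Ce^{-c(n+|x|)}\qquad(|x|>Ln).\tag{3}$$

*In that case $\Omega$ is a finite disjoint union of cosets $\Sigma_k$ of subtori. The points of $\Sigma_k$ have a common drift and a common type, and (d) holds with these triples. If $\phi$ has finite support, (2) holds for all $x$.*

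**Theorem 2.** *If $F$ is only $C^\infty$, then (a) and (c) are still equivalent. When they hold, $\Omega$ has the structure just described, and*
$$\|\phi^{(n)}\|_p\asymp n^{-(1-1/p)\min_k\mu_k}\qquad(1\le p\le\infty).$$

Theorem 2 rests on a unique continuation theorem. Let $B(\mathbb R)$ be the algebra of Fourier transforms $\widehat\tau(s)=\int e^{ixs}\,d\tau(x)$ of finite complex measures, normed by the total variation of $\tau$.

**Theorem 3.** *Let $f\in B(\mathbb R)$ satisfy $\sup_n\|f^n\|<\infty$. If $f(s)=1+O(|s|^j)$ as $s\to0$ for every $j$, then $f\equiv1$.*

**What is new.**

1. The main new implication is (b)$\Rightarrow$(c) for $d\ge2$. It shows that stability alone implies Gaussian bounds, and that for finite $\Omega$ the hypothesis of [1, 13] is necessary.
2. The bound (2) is new for infinite $\Omega$. For example, $F=1-\frac12\sin^2\frac{\xi_1}2\,(1+\sin^2\frac{\xi_2}2)$ gives $|\phi^{(n)}(x)|\le Cn^{-1/2}e^{-cx_1^2/n-c|x_2|}$. For finite $\Omega$, (c)$\Rightarrow$(d) is the theorem of [1], which contains the main theorem of [6].
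3. Theorem 2 answers the stability question of [13] for the whole class of smooth symbols considered there, with no finite-order assumption. Theorem 3 also appears to be new.

Heiberg [11] found a trigonometric polynomial on $\mathbb T^2$ whose powers have logarithmically growing norms. So $\log n$ in (b) cannot be replaced by a function of larger order. Section 7 verifies such an example directly.

The proofs are self-contained, but several ideas are borrowed. Rescaling a multiplier to obtain necessary conditions is classical [2]. The successive choice of weights in Proposition 7 is modelled on Catlin's multitype [3]. Using a separate contour shift near each maximum comes from [7, 1]. The appearance of cosets in $\Omega$ for stable $\phi$ goes back to Schreiber [14]. Lemma 9 combines concentration-compactness with an integrality argument of the kind used to prove Cohen's idempotent theorem [5].

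## 2. Preliminaries

Fix $\omega\in\Omega$ and $A\in GL_d(\mathbb R)$. Write $\alpha=\alpha_\omega$, $P=P_\omega\circ A$, and
$$G(\xi)=F(\omega)^{-1}e^{-i\alpha\cdot A\xi}F(\omega+A\xi),\qquad\xi\in\mathbb R^d .$$
Then $|G|\le1$, and $G=e^{-P}$ near $0$. Let $\nu_n$ be the measure with mass $F(\omega)^{-n}e^{ix\cdot\omega}\phi^{(n)}(x)$ at $A^{\mathsf T}(x-n\alpha)$, for $x\in\mathbb Z^d$. Then
$$G(\xi)^n=\int e^{iy\cdot\xi}\,d\nu_n(y),\qquad\|\nu_n\|=\|\phi^{(n)}\|_1.\tag{4}$$

For $w\in(0,\infty)^d$ and $t>0$, put $t^w\xi=(t^{w_1}\xi_1,\dots,t^{w_d}\xi_d)$. The monomial $\xi^\beta$ has *weight* $w\cdot\beta$. We say that $P$ has *principal part $Q$ for $w$* if every monomial in its Taylor series has weight at least $1$, and $Q$ is the sum of the terms of weight $1$. We allow $Q=0$. Taylor's formula then gives $\delta>0$ such that
$$\varepsilon^{-1}P(\varepsilon^w\xi)=Q(\xi)+O(\varepsilon^\delta)\qquad(\varepsilon\to0),\tag{5}$$
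locally uniformly in $\xi$. In particular, $\operatorname{Re}Q\ge0$ on $\mathbb R^d$.

**Lemma 4.** *Let $x_0\in\mathbb R^d$, $\lambda_1,\dots,\lambda_d\ge1$ and $y=A^{\mathsf T}(x-x_0)$. Then*
$$\sum_{x\in\mathbb Z^d}\prod_j\lambda_j^{-1}(1+|y_j|/\lambda_j)^{-2}\le C_A .\tag{6}$$
*If $u\in C_c^\infty(\mathbb R^d)$ and $\tilde u(\eta)=u(\eta_1/\lambda_1,\dots,\eta_d/\lambda_d)$, then*
$$\sum_{x\in\mathbb Z^d}\Big|\int u(\xi)e^{-iy\cdot\xi}d\xi\Big|\le C_A\sum_{|\gamma|\le2d}\|\partial^\gamma\tilde u\|_{L^1}.\tag{7}$$

*Proof.* The summand in (6) changes by a bounded factor when $x$ moves in a unit cube. So the sum is at most a constant times the integral, which does not depend on $\lambda$ or $x_0$. For (7), change variables to $\eta$, integrate by parts with $\prod_j(1-\partial_j^2)$, and use (6). ∎

Given a type $(A,m)$, write $\xi=(\xi',\xi'')\in\mathbb R^r\times\mathbb R^{d-r}$, and split multi-indices in the same way. Put $w'=(1/m_1,\dots,1/m_r)$. Consider two conditions.

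* **(V)** Whenever $w'\cdot\beta'<1$, we have $\partial_{\xi'}^{\beta'}P(0,\xi'')=0$ for all small $\xi''$.
* **(E)** The polynomial $Q(\xi')=\sum_{w'\cdot\beta'=1}\partial_{\xi'}^{\beta'}P(0)\,\xi'^{\beta'}/\beta'!$ has positive real part on $\mathbb R^r\setminus\{0\}$.

**Lemma 5.** *The point $\omega$ is parabolic of type $(A,m)$ if and only if (V) and (E) hold. In that case, as $\xi\to0$,*
$$P(\xi)=Q(\xi')+o(N(\xi)),\qquad|\partial^\gamma P(\xi)|\le C_\gamma N(\xi)^{\max(0,\,1-w'\cdot\gamma')}.\tag{8}$$
*If $F$ is analytic, (8) also holds for complex $\xi$.*

*Proof.* If $r=0$, both (1) and (V) say that $P\equiv0$ near $0$. So let $r\ge1$.

If (1) holds, then $P(\varepsilon^{w'}\xi',\xi'')=O(\varepsilon)$ for each $\xi'$ and each small $\xi''$. This excludes terms of weight less than $1$ from the Taylor series of $P(\cdot,\xi'')$, which is (V). Also
$$\operatorname{Re}Q(\xi')=\lim_{\varepsilon\to0}\varepsilon^{-1}\operatorname{Re}P(\varepsilon^{w'}\xi',0)\ge cN(\xi),$$
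which gives (E).

Conversely, assume (V) and (E). Taylor's formula in $\xi'$, with integral remainder of order $1+\max m_j$, gives a finite sum
$$P(\xi)=\sum_{w'\cdot\beta'\ge1}c_{\beta'}(\xi)\,\xi'^{\beta'} .$$
The coefficients are smooth, and holomorphic if $F$ is analytic. Moreover $Q=\sum_{w'\cdot\beta'=1}c_{\beta'}(0)\xi'^{\beta'}$. Since $|\xi'^{\beta'}|\le N(\xi)^{w'\cdot\beta'}$, both parts of (8) follow. By (E) and homogeneity, $\operatorname{Re}Q\asymp|Q|\asymp N$ for real arguments. This gives (1). ∎

## 3. Sublogarithmic growth forces parabolicity

The next lemma is the key step. If translation by a zero of $\operatorname{Re}Q$ changes $Q$, then a single $\phi^{(n)}$ carries a fixed amount of mass at each of about $\log n$ spatial scales.

**Lemma 6.** *Let $F$ be smooth and assume (b). Suppose that $P$ has principal part $Q$ for some $w\in(0,\infty)^d$. Then $Z=\{a\in\mathbb R^d:\operatorname{Re}Q(a)=0\}$ is a linear subspace, and $Q(a+\eta)=Q(\eta)$ for all $a\in Z$ and $\eta\in\mathbb R^d$.*

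*Proof.* Fix $a\in Z$. We claim that the polynomial
$$\eta\mapsto Q(a+\eta)-Q(a)-Q(\eta)$$
is zero. Suppose not. By the binomial formula, all its monomials have weight in $(0,1)$. Let $\theta$ be the least weight that occurs, and let $q$ be the part of weight $\theta$. Then
$$t\big[Q(a+t^{-w/\theta}\eta)-Q(a)\big]\longrightarrow q(\eta)\qquad(t\to\infty).\tag{9}$$

Take $\delta$ from (5) and put $\gamma=\delta/(2+2\delta)$. For $1\le t\le n^\gamma$, set
$$\varepsilon=t/n,\qquad\lambda=n\,t^{1/\theta-1},\qquad g_{n,t}(\eta)=e^{tQ(a)}\,G(\varepsilon^wa+\lambda^{-w}\eta)^n .$$
Since $\operatorname{Re}Q(a)=0$, we have $|g_{n,t}|\le1$. The argument of $G$ equals $\varepsilon^w(a+t^{-w/\theta}\eta)$. For fixed $\eta$ and large $n$, (5) therefore gives
$$nP(\varepsilon^wa+\lambda^{-w}\eta)=tQ(a+t^{-w/\theta}\eta)+O(t\varepsilon^\delta),$$
and $t\varepsilon^\delta=t^{1+\delta}n^{-\delta}\le n^{-\delta/2}$. By (9), $g_{n,t}\to e^{-q}$ pointwise along every sequence of pairs with $t\to\infty$ and $t\le n^\gamma$.

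The function $e^{-q}$ is bounded and nonconstant, so it is not a polynomial. Its distributional Fourier transform is therefore not supported in $\{0\}$. Hence there is a Schwartz function $h$ with
$$\int e^{-q}h=2,\qquad\psi(y):=\int e^{iy\cdot\eta}h(\eta)\,d\eta\in C_c^\infty(\mathbb R^d\setminus\{0\}).$$
By dominated convergence, there is $t_0\ge1$ such that $|\int g_{n,t}h|\ge1$ whenever $t_0\le t\le n^\gamma$. Let $S=\operatorname{supp}\psi$. For such $t$, (4) and Fubini's theorem give
$$1\le\Big|\int e^{iy\cdot\varepsilon^wa}\,\psi(\lambda^{-w}y)\,d\nu_n(y)\Big|\le\|\psi\|_\infty\,|\nu_n|(\lambda^wS).$$

Since $S$ is compact and avoids $0$, there is $\Lambda>1$ such that $S\cap\rho^wS=\emptyset$ for all $\rho\ge\Lambda$. For fixed $n$, use the values $t=t_0\Lambda^{j\theta/(1-\theta)}$, $j=0,1,\dots$, that do not exceed $n^\gamma$. Successive values of $\lambda$ have ratio $\Lambda$, so the sets $\lambda^wS$ are pairwise disjoint. For all large $n$ there are at least $c\log n$ of them. Thus $\|\phi^{(n)}\|_1\ge c'\log n$ for all large $n$, contradicting (b). This proves the claim.

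Iterating the claim gives $Q(sa+\eta)=sQ(a)+Q(\eta)$ for all $s\in\mathbb N$. Both sides are polynomials in $s$, so this holds for all real $s$. Take $\eta=0$ and differentiate at $s=0$. Since $Q$ has no linear terms, we get $Q(a)=0$. Hence $Q(sa+\eta)=Q(\eta)$ for all $s$ and $\eta$. Taking $\eta\in Z$ shows that $Z$ is a subspace. ∎

**Proposition 7.** *Let $F$ be smooth and assume (b). For every $\omega\in\Omega$ there is a type $(A,m)$ for which (E) holds, together with*

* **(V₀)** *Every monomial $\xi^\beta$ in the Taylor series of $P$ at $0$ has $w'\cdot\beta'\ge1$.*

*Proof.* A *stage of rank $r$* consists of linear coordinates $\xi=(\xi',\xi'')\in\mathbb R^r\times\mathbb R^{d-r}$, a number $\sigma>0$, and weights $w'\in[\sigma,\infty)^r$, such that:

* $P$ has a principal part $Q$ for $(w',\sigma,\dots,\sigma)$;
* $Q$ depends only on $\xi'$, and $\operatorname{Re}Q>0$ on $\mathbb R^r\setminus\{0\}$.

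Since $P=O(|\xi|^2)$, there is a stage of rank $0$, with $\sigma=1$ and $Q=0$. Every stage of rank $d$ satisfies (V₀). We show that a stage violating (V₀) yields a stage of larger rank.

Let $\mathcal B\neq\emptyset$ be the set of exponents $\beta$ in the Taylor series with $w'\cdot\beta'<1$. Each $\beta\in\mathcal B$ has total weight at least $1$, so $\beta''\ne0$. It therefore does not occur in $Q$, and so $w'\cdot\beta'+\sigma|\beta''|>1$. Put
$$\sigma_*=\max_{\beta\in\mathcal B}\frac{1-w'\cdot\beta'}{|\beta''|}.$$
Only finitely many $\beta$ give a ratio above any fixed positive number. Hence the maximum exists, and $0<\sigma_*<\sigma$.

By this choice, $P$ has a principal part $Q_*$ for $w_*=(w',\sigma_*,\dots,\sigma_*)$. It depends nontrivially on $\xi''$, and $Q_*(\xi',0)=Q(\xi')$. By Lemma 6, $Z=\{\operatorname{Re}Q_*=0\}$ is a subspace, and $Q_*$ is invariant under translation by $Z$.

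By homogeneity, $Z$ is invariant under $t^{w_*}$. All entries of $w'$ exceed $\sigma_*$. So if $(a',a'')\in Z$, then
$$(0,a'')=\lim_{t\to0}t^{-\sigma_*}\,t^{w_*}(a',a'')\in Z .$$
It follows that $(a',0)\in Z$, and hence $a'=0$. Thus $Z\subset\{0\}\times\mathbb R^{d-r}$. The inclusion is strict, because $Q_*$ depends on $\xi''$.

Make a linear change of the variables $\xi''$ so that $Z$ is spanned by the last $\dim Z$ coordinate vectors. This preserves $w_*$-weights. Now $Q_*$ depends only on the first $r_*=d-\dim Z>r$ variables, and its real part is positive definite in them. So we have a stage of rank $r_*$, with $\sigma_*$ in place of $\sigma$.

After at most $d$ steps we reach a stage satisfying (V₀). The restriction of its $Q$ to the $j$-th axis, $j\le r$, is a nonzero monomial $c_j\xi_j^{m_j}$ with $m_jw'_j=1$. Its real part is positive for both signs of $\xi_j$, so $m_j$ is even. ∎

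**Proof of (b)$\Rightarrow$(c) in Theorem 1.** Take the type given by Proposition 7. By (V₀), the functions of $\xi''$ in (V) have zero Taylor series at $0$. They are analytic, so they vanish near $0$. Lemma 5 gives (c). ∎

## 4. The Gaussian bound

**Lemma 8.** *Let $F$ be smooth and assume (c). Then $\Omega$ is a finite disjoint union of cosets $\Sigma_k$ of subtori. The points of $\Sigma_k$ have a common drift $\alpha_k$ and a common type $(A_k,m^k)$. The $\Sigma_k$ have disjoint open neighbourhoods $U_k$ such that, for each fixed $c>0$,*
$$\int_{U_k}|F|^{cn}\,d\xi\asymp n^{-\mu_k}.\tag{10}$$
*If $F$ is analytic, the $U_k$ can be chosen so that, for some $c_0,C_0,\varepsilon_0>0$,*
$$|F(\xi+iA_k\eta)|\le|F(\xi)|^{c_0}\exp\big(-\alpha_k\cdot A_k\eta+C_0N_k(\eta)\big)\tag{11}$$
*for all $\xi\in U_k$ and all $\eta\in\mathbb R^d$ with $|\eta|\le\varepsilon_0$.*

*Proof.* Let $\omega$ have type $(A,m)$, and put $W=A(\{0\}\times\mathbb R^{d-r})$. By (1), $\Omega$ coincides with $\omega+W$ near $\omega$. Also $P_\omega$ and $\nabla P_\omega$ vanish at small $z\in W$. For such $z$ we get
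$$\alpha_{\omega+z}=\alpha_\omega,\qquad P_{\omega+z}(\xi)=P_\omega(z+\xi).$$
So $\omega+z$ has the same drift and type as $\omega$.

Call $\omega,\tilde\omega\in\Omega$ equivalent if they have the same drift and $\operatorname{Re}P_\omega\asymp\operatorname{Re}P_{\tilde\omega}$ near $0$. We have shown that the classes are open in $\Omega$. They are therefore compact and finite in number. Since $|P_\omega|\asymp\operatorname{Re}P_\omega$ for every $\omega$, one type, and hence one $W$, serves a whole class.

For $\omega$ in a class, the set of $z\in W$ with $\omega+z$ in that class is open and closed in $W$. So it is all of $W$. Each class is thus a union of cosets of the image of $W$ in $\mathbb T^d$. These cosets are open in $\Omega$, so they too are compact and finite in number. The image of $W$ is then a compact connected subgroup, that is, a subtorus.

Let $U_k$ be a finite union of small boxes $\omega+A_k(-\varepsilon,\varepsilon)^d$, with $\omega\in\Sigma_k$, which cover $\Sigma_k$ and on which (1) holds. Integrating (1) in each box gives (10).

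For (11), work in one such box. On the compact set $\{(\xi',\eta'):N(\xi)+N(\eta)=1\}$, the function $\operatorname{Re}Q(\xi'+i\eta')$ is bounded. By (E), it is also bounded below by a positive constant near $\eta'=0$. By homogeneity, it follows that
$$\operatorname{Re}Q(\xi'+i\eta')\ge2cN(\xi)-CN(\eta)$$
everywhere, for suitable $c,C>0$. The error in (8) is $o(N(\xi)+N(\eta))$. Hence, for small $\xi$ and $\eta$,
$$\operatorname{Re}P(\xi+i\eta)\ge cN(\xi)-C_0N(\eta)\ge c_0\operatorname{Re}P(\xi)-C_0N(\eta).$$
This is (11) in a sufficiently small box. Finitely many boxes are used, so the constants can be taken uniform. ∎

**Proof of (c)$\Rightarrow$(d) in Theorem 1.** Choose $\rho>0$ and $M\ge1$ such that $F$ is holomorphic near $\{|\operatorname{Im}\zeta|\le\rho\}$ and bounded there by $M$. The form $F(\zeta)^ne^{-ix\cdot\zeta}d\zeta_1\wedge\dots\wedge d\zeta_d$ is closed and periodic. By Stokes' theorem, for every smooth $v:\mathbb T^d\to\mathbb R^d$ with $|v|\le\rho$,
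$$\phi^{(n)}(x)=\frac1{(2\pi)^d}\int_{\mathbb T^d}F(\xi+iv(\xi))^n\,e^{-ix\cdot\xi+x\cdot v(\xi)}\det\big(I+i\nabla v(\xi)\big)\,d\xi.\tag{12}$$
The constant choice $v=-\rho x/|x|$ gives $|\phi^{(n)}(x)|\le M^ne^{-\rho|x|}$. This implies (3) for every sufficiently large $L$. Fix such an $L$. If $\phi$ has finite support, take $L$ so large that $\phi^{(n)}(x)=0$ for $|x|>Ln$.

Choose $\chi_k\in C_c^\infty(U_k)$ with $0\le\chi_k\le1$ and $\chi_k=1$ on an open neighbourhood $V_k$ of $\Sigma_k$. By compactness, there are $\delta>0$ and $0<\varepsilon_1\le\min(\rho,\delta/L)$ such that
$$|F(\xi+iv)|\le e^{-2\delta}\qquad\text{for }\xi\notin\textstyle\bigcup_kV_k,\ |v|\le\varepsilon_1 .$$

Let $|x|\le Ln$. For each $k$, put $y=A_k^{\mathsf T}(x-n\alpha_k)$. Suppressing $k$ from $r$ and $m_j$, define $\eta^k\in\mathbb R^d$ by
$$\eta^k_j=-\kappa\,\operatorname{sgn}(y_j)\,(|y_j|/n)^{1/(m_j-1)}\quad(j\le r),\qquad\eta^k_j=-\kappa\,\operatorname{sgn}(y_j)\quad(j>r).$$
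We use $v=\sum_k\chi_kA_k\eta^k$ in (12). Since $|y|/n$ is bounded, we can fix $\kappa\in(0,1)$, independent of $n$ and $x$, such that
$$|\eta^k|\le\varepsilon_0,\qquad|v|\le\varepsilon_1,\qquad C_0\kappa\le\tfrac12 .$$
The determinant in (12) is then uniformly bounded. Moreover,
$$y\cdot\eta^k+C_0nN_k(\eta^k)=-\sum_{j\le r}(\kappa-C_0\kappa^{m_j})\,n\Big(\frac{|y_j|}n\Big)^{\frac{m_j}{m_j-1}}-\kappa\sum_{j>r}|y_j|\le-\frac\kappa2D_k(n,x).$$
On $V_k$ we have $v=A_k\eta^k$. By (11) and (10), the contribution of $V_k$ to (12) is at most
$$Ce^{-\kappa D_k/2}\int_{U_k}|F|^{c_0n}\le Cn^{-\mu_k}e^{-\kappa D_k/2}.$$
The rest of the torus contributes at most $Ce^{-2\delta n+L\varepsilon_1n}\le Ce^{-\delta n}$. Since $D_1(n,x)\le Cn$ for $|x|\le Ln$, this is at most $Cn^{-\mu_1}e^{-cD_1}$ for small $c$. This proves (2). ∎

**End of the proof of Theorem 1.** For each triple in (d), put $\lambda_j=n^{1/m_j}$ for $j\le r$ and $\lambda_j=1$ for $j>r$. Then $n^{-\mu}e^{-cD}$ is at most a constant times the summand in (6). The right side of (3) also has a bounded sum over $x$. So (d)$\Rightarrow$(a). The implication (a)$\Rightarrow$(b) is trivial. ∎

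## 5. Proof of Theorem 3

The only idempotents of $B(\mathbb R)$ are $0$ and $1$. We need a local and approximate form of this fact.

**Lemma 9.** *Let $I$ be a bounded open interval and let $H\ge1$. Suppose that $u_k\in B(\mathbb R)$, $\|u_k\|\le H$, and $u_k^2-u_k\to0$ in $L^2(I)$. Then a subsequence converges in $L^2(I)$ to the constant $0$ or to the constant $1$.*

*Proof.* **Step 1: decomposition.** Write $u_k=\widehat{\tau_k}$. List distinct integers $l_{1,k},l_{2,k},\dots$ so that the intervals $[l_{j,k},l_{j,k}+1)$ carry all the mass of $|\tau_k|$, and their masses $a_{j,k}$ are nonincreasing in $j$. Then $\sum_ja_{j,k}\le H$, $a_{j,k}\le H/j$, and
$$u_k(s)=\sum_{j\ge1}e^{il_{j,k}s}v_{j,k}(s).$$
Here $v_{j,k}$ is the transform of a measure on $[0,1)$ of norm $a_{j,k}$. So $v_{j,k}$ and all its derivatives are bounded by $a_{j,k}$.

Let $T_{J,k}$ be the sum over $j>J$, and let $I^+=I+[-1,1]$. Take a Schwartz function $\vartheta\ge\mathbf 1_{I^+}$ whose Fourier transform is supported in $[-1,1]$. Write $\int|T_{J,k}|^2\vartheta$ as a double integral against the measures. Only equal or adjacent unit intervals interact, so
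$$\|T_{J,k}\|_{L^2(I^+)}^2\le C\sum_{j>J}a_{j,k}^2\le CH^2/J.\tag{13}$$

Pass to a diagonal subsequence along which $\tau_k\to\tau$ in the weak-star topology and, for each $j$:

* $a_{j,k}\to a_j$, so that $\sum_j a_j\le H$;
* $v_{j,k}$ converges locally uniformly to a smooth function;
* either $l_{j,k}$ is eventually constant or $|l_{j,k}|\to\infty$.

Then $u_k\to u:=\widehat\tau$ weakly in $L^2(I)$.

**Step 2: no high frequency survives.** We claim that if $|x_k|\to\infty$ and $\psi\in C_c^\infty(I)$, then
$$c_k:=\int u_k(s)\psi(s)e^{-ix_ks}\,ds\longrightarrow0.\tag{14}$$
Fix $J_0$ with $\sum_{j>J_0}a_j<1/10$. Partition the product of $J_0$ unit circles into $p_0$ sets, each of diameter at most $1/(4H)$ in every coordinate. Two of the $p_0+1$ points
$$\big(e^{i\pi p\,l_{j,k}/(p_0x_k)}\big)_{j\le J_0},\qquad p=0,\dots,p_0,$$
lie in the same set. Taking the difference of their indices gives $h_k=\pi p_k/(p_0x_k)$, with $1\le p_k\le p_0$, such that
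$$h_k\to0,\qquad|e^{il_{j,k}h_k}-1|\le\frac1{4H}\quad(j\le J_0),\qquad|e^{ix_kh_k}-1|\ge\frac2{p_0}.$$

Let $\Delta_k=u_k(\cdot+h_k)-u_k$. For fixed $J>J_0$, write $\Delta_k=X_k+Y_k$, where $Y_k=T_{J,k}(\cdot+h_k)-T_{J,k}$. For large $k$,
$$|X_k|\le\frac14+2\sum_{J_0<j\le J}a_{j,k}+H|h_k|\le\frac12 .$$
Thus $|X_k|=\operatorname{dist}(X_k,\mathbb Z)$, and therefore
$$|\Delta_k|\le\operatorname{dist}(\Delta_k,\mathbb Z)+2|Y_k| .$$
For complex $z$ we have $\operatorname{dist}(z,\{0,1\})\le2|z^2-z|$. So the first term on the right tends to $0$ in $L^2(\operatorname{supp}\psi)$. By (13), the second has norm $O(J^{-1/2})$. Since $J$ is arbitrary, $\Delta_k\to0$ in $L^2(\operatorname{supp}\psi)$. Finally,
$$\int\Delta_k\psi\, e^{-ix_ks}\,ds=(e^{ix_kh_k}-1)c_k+O(|h_k|),$$
which proves (14).

**Step 3: strong convergence.** Let $\psi\in C_c^\infty(I)$. For each $j$,
$$\int(u_k-u)\,\overline{v_{j,k}}\,e^{-il_{j,k}s}\,\psi\,ds\to0 .$$
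If $l_{j,k}$ is eventually constant, this follows from weak convergence. Otherwise it follows from (14) and the Riemann–Lebesgue lemma. Summing over $j\le J$ and using (13), we get $\int(u_k-u)\overline{u_k}\psi\to0$. Weak convergence also gives $\int(u_k-u)\overline u\psi\to0$.

Hence $\int|u_k-u|^2\psi\to0$. The functions are uniformly bounded, so $u_k\to u$ in $L^2(I)$. The continuous function $u$ then satisfies $u^2=u$ on $I$. So it is identically $0$ or identically $1$ there. ∎

**Proof of Theorem 3.** Put $H=\sup_{n\ge0}\|f^n\|$ and $g=|1-f|$. Power boundedness gives $|f|\le1$. Let $M(R)$ be the lower median of $g$ on $(-R,R)$:
$$M(R)=\min\big\{\lambda\ge0:\ \operatorname{meas}\{|s|<R:g(s)\le\lambda\}\ge R\big\}.$$
Each of the sets $\{g\le M(R)\}$ and $\{g\ge M(R)\}$ occupies at least half of $(-R,R)$. We claim that there is $C$ with
$$M(2R)\le CM(R)\qquad\text{for all }R>0.\tag{15}$$

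Suppose not. For $k\ge2$, choose $R_k$ with $M_k:=M(2R_k)>k^{2k}M(R_k)$. The $k$ intervals
$$(k^{-2j}M_k,\ k^{2-2j}M_k),\qquad1\le j\le k,$$
are disjoint. Let $I=(-2,2)$. For one of these intervals, written $(\lambda_k/k,\,k\lambda_k)$, the set of $s\in I$ for which $g(R_ks)$ lies in it has measure at most $4/k$. Note that
$$M(R_k)\le\lambda_k/k,\qquad k\lambda_k\le M_k\le2 .$$
Put $n_k=\lceil1/\lambda_k\rceil$, so that $1\le n_k\lambda_k\le2$, and define
$$u_k(s)=\frac1{n_k}\sum_{n=0}^{n_k-1}f(R_ks)^n,\qquad\|u_k\|\le H .$$

* Where $g(R_ks)\le\lambda_k/k$, we have $|u_k-1|\le n_kg(R_ks)\le2/k$. This happens on a subset of $I$ of measure at least $1$.
* Where $g(R_ks)\ge k\lambda_k$, we have $|u_k|\le2/(n_kg(R_ks))\le2/k$. This happens on a subset of $I$ of measure at least $2$.

The rest of $I$ has measure at most $4/k$, and $|u_k|\le 1$ there. So $u_k^2-u_k\to0$ in $L^2(I)$, but no subsequence converges to $0$ or to $1$. This contradicts Lemma 9 and proves (15).

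By (15), $M(1)\le C^jM(2^{-j})$. The right side tends to $0$, because $g$ vanishes to infinite order at $0$. So $E=\{f=1\}$ meets $(-1,1)$ in positive measure. The means $k^{-1}\sum_{n<k}f^n$ have norm at most $H$ and converge pointwise and boundedly to $\mathbf 1_E$. Lemma 9, applied on each bounded open interval containing $(-1,1)$, shows that $E$ has full measure. Since $f$ is continuous, $f\equiv1$. ∎

## 6. Proof of Theorem 2

**(a)$\Rightarrow$(c).** Let $H=\sup_n\|\phi^{(n)}\|_1$. Fix $\omega\in\Omega$ and take the type from Proposition 7. By Lemma 5, it suffices to prove (V). For $w'\cdot\beta'<1$, define
$$b_{\beta'}(\xi'')=\frac1{\beta'!}\,\partial^{\beta'}_{\xi'}(G-1)(0,\xi''),\qquad\xi''\in\mathbb R^{d-r}.$$
The Taylor series of $G-1=e^{-P}-1$ inherits (V₀) from $P$. So each $b_{\beta'}$ vanishes to infinite order at $0$. We show that all of them vanish identically.

Fix $\xi''$. By (4), the powers of $s\mapsto G(0,s\xi'')$ have norm at most $H$ in $B(\mathbb R)$. Theorem 3 shows that this function is identically $1$. Thus $b_0\equiv0$.

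Suppose that some $b_{\beta'}\not\equiv0$, and let $\theta\in(0,1)$ be the least weight $w'\cdot\beta'$ for which this happens. Put
$$b(\eta',\xi'')=\sum_{w'\cdot\beta'=\theta}b_{\beta'}(\xi'')\,\eta'^{\beta'} .$$
Fix $\eta'$ and $\xi''$, and let $f(s)=\exp b(\eta',s\xi'')$. For each $s$, Taylor's formula gives
$$G(n^{-w'/\theta}\eta',s\xi'')=1+\frac{b(\eta',s\xi'')}n+o(1/n).$$
Hence, for each integer $p\ge1$,
$$f(s)^p=\lim_{n\to\infty}G(n^{-w'/\theta}\eta',s\xi'')^{np}.$$
By (4), the functions of $s$ on the right have norm at most $H$ in $B(\mathbb R)$. A continuous pointwise limit of such functions also has norm at most $H$. Indeed, take a weak-star limit of the measures and test against Schwartz functions, using dominated convergence.

So $\|f^p\|\le H$ for all $p$, and Theorem 3 gives $f\equiv1$. The continuous function $s\mapsto b(\eta',s\xi'')$ therefore takes values in $2\pi i\mathbb Z$. It vanishes at $s=0$, so it vanishes identically. Since $\eta'$ and $\xi''$ were arbitrary, $b\equiv0$. This contradicts the choice of $\theta$.

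Thus, for each $\xi''$, the Taylor series of $G(\cdot,\xi'')-1$ contains only monomials of weight at least $1$. For small $\xi''$ the same is true of $P=-\log G$. This is (V).

**(c)$\Rightarrow$(a).** Take a finite smooth partition of unity on $\mathbb T^d$, with one function $\chi_0$ supported off $\Omega$ and the others supported in small neighbourhoods of points of $\Omega$. The $C^{2d}$ norm of $\chi_0F^n$ decays exponentially, and hence so does the $\ell^1$ norm of its Fourier coefficients.

Let $\chi$ be supported in a neighbourhood of $\omega\in\Omega$ where (1) and (8) hold. Up to a constant factor, the Fourier coefficients of $\chi F^n$ have modulus
$$\Big|\int\chi(\omega+A\xi)\,e^{-nP(\xi)}e^{-iy\cdot\xi}\,d\xi\Big|,\qquad y=A^{\mathsf T}(x-n\alpha),$$
where the integral is over a neighbourhood of $0$. Apply (7) with $\lambda_j=n^{1/m_j}$ for $j\le r$ and $\lambda_j=1$ for $j>r$. By (1) and (8), the function $P_n(\eta)=nP(n^{-w'}\eta',\eta'')$ satisfies
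$$\operatorname{Re}P_n\ge cN(\eta),\qquad|\partial^\gamma P_n|\le C_\gamma(1+N(\eta))$$
on the support of the rescaled cutoff. On that support $\eta''$ is bounded, and so are the derivatives of the cutoff. The right side of (7) is therefore bounded uniformly in $n$. This proves (a).

**The $\ell^p$ norms.** Lemma 8 gives the structure of $\Omega$. Put $\mu_*=\min_k\mu_k$. By (10), Fourier inversion and Parseval's identity,
$$\|\phi^{(n)}\|_\infty\le Cn^{-\mu_*},\qquad\|\phi^{(n)}\|_2^2\asymp n^{-\mu_*}.$$
Interpolation with (a) gives the upper bound for every $p$. The lower bound follows from $\|\phi^{(n)}\|_2^2\le\|\phi^{(n)}\|_p\|\phi^{(n)}\|_{p'}$, where $p'$ is the conjugate exponent. ∎

## 7. The logarithm is optimal

**Proposition 10.** *Let $s_j=\sin^2(\xi_j/2)$, and let $\phi$ be the finitely supported function on $\mathbb Z^2$ with symbol*
$$F=(1-s_1s_2)(1-s_1^3)(1-s_2^3).$$
*Then $\Omega=\{0\}$, and $\|\phi^{(n)}\|_1\asymp\log n$ for $n\ge2$.*

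*Proof.* Clearly $0\le F\le1$, and $F=1$ only at $0$. For $w=(\frac14,\frac14)$, the principal part of $P_0$ is $\xi_1^2\xi_2^2/16$. Its zero set is not a subspace. By Lemma 6, (b) fails, which is the lower bound.

The factor $(1-s_1^3)(1-s_2^3)$ is stable by Theorem 1. For the upper bound it thus suffices to treat $(1-s_1s_2)^n$, with $n\ge8$. Choose $\chi\in C_c^\infty(-4,4)$ whose $2\pi\mathbb Z$-translates sum to $1$. Then $\chi=1$ on $[-2,2]$. The Fourier coefficients in question are
$$(2\pi)^{-2}\int_{\mathbb R^2}\chi(\xi_1)\chi(\xi_2)(1-s_1s_2)^ne^{-ix\cdot\xi}\,d\xi .$$
Choose the integer $J$ with $2^J\le\sqrt n<2^{J+1}$, and split
$$\chi(\xi_1)=\sum_{0\le j<J}\big[\chi(2^j\xi_1)-\chi(2^{j+1}\xi_1)\big]+\chi(2^J\xi_1).$$
Apply (7) to the $j$-th piece, $0\le j\le J$, with $\lambda_1=2^j$ and $\lambda_2=2^{-j}\sqrt n$. On the rescaled support we have $|\eta_1|\le4$ and
$$ns_1s_2=\lambda_1^2\sin^2\frac{\eta_1}{2\lambda_1}\cdot\lambda_2^2\sin^2\frac{\eta_2}{2\lambda_2}\ge c\,\eta_1^2\eta_2^2 .$$
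All $\eta$-derivatives of $ns_1s_2$ are $O(1+\eta_2^2)$ there. So the derivatives of order at most $4$ of the rescaled piece are bounded by $C(1+\eta_2^2)^4e^{-c\eta_1^2\eta_2^2/2}$.

On the support, $|\eta_1|\ge1$ if $j<J$, and $|\eta_2|\le8$ if $j=J$. Each of the $J+1=O(\log n)$ pieces therefore contributes $O(1)$. ∎
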